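# Sharp boundary growth of the Hessian in optimal transport between convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nabla u$ be the optimal map between the uniform measures on two bounded convex domains in $\mathbb R^n$, and let $d$ be the distance to the boundary. The best known bound was $\|D^2u\|\le C_\varepsilon d^{-\varepsilon}$. We determine the true rate. In the plane it is $\log(1/d)$ for a fixed pair of domains, and $\log^3(1/d)$ if the constant may depend only on the diameters. For $n\ge3$ the uniform rate is $\exp(C\sqrt{\log(1/d)})$. Examples show that all three rates are sharp. The upper bounds also hold for positive Hölder densities.

## 1. Introduction

Let $\mathcal K_n(R)$ be the set of pairs $(\Omega,\Omega^*)$ of open convex subsets of $\mathbb R^n$ with volume $1$ and diameter at most $R$. Let $T=\nabla u$ be Brenier's optimal map between their uniform measures. Write $d(x)=\operatorname{dist}(x,\partial\Omega)$, $\ell(r)=\log(e+1/r)$, and
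$$\Phi_n(R,r)=\sup\{\|D^2u(x)\| : (\Omega,\Omega^*)\in\mathcal K_n(R),\ x\in\Omega,\ d(x)\ge r\}.$$

### Known results

Caffarelli [C3] proved that $u\in C^{1,\delta}(\overline\Omega)$ for some $\delta>0$. Global $C^{2,\alpha}$ estimates hold when the boundaries are smoother [C4, U, CLW, CT]. For arbitrary convex domains the best results are the following.

* Savin and Yu [SY] proved for $n=2$ that $\|D^2u(x)\|\le C(\varepsilon,R)\,d(x)^{-\varepsilon}$ for every $\varepsilon>0$. Hence $u\in C^{1,1-\varepsilon}\cap W^{2,p}$ for all $p<\infty$.
* Collins and Tong [CT] extended this regularity to all dimensions and Dini densities. Chen, Li and Wang [CLiW] extended it to continuous densities.
* Global $C^{1,1}$ regularity can fail [JMPS]. Criteria for $C^{1,1}$ regularity at a given boundary point appear in [CT, CFT].

To my knowledge, no bound better than $d^{-\varepsilon}$ was known for general convex domains in any dimension $n\ge2$. See the account in the introduction of [CFT].

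### New results

**Theorem 1.** *Let $(\Omega,\Omega^*)\in\mathcal K_2(R)$.*

*(a) $\|D^2u(x)\|\le C(R)\,\ell(d(x))^3$ for all $x\in\Omega$.*

*(b) $\|D^2u(x)\|\le C(\Omega,\Omega^*)\,\ell(d(x))$ for all $x\in\Omega$.*

*(c) Both rates are sharp. For all small $r$, pairs of triangles give $\Phi_2(3,r)\ge c\,\ell(r)^3$. If $\Omega$ is a triangle and $\Omega^*$ is a square, then $\sup_{d(x)\ge r}\|D^2u(x)\|\ge c\,\ell(r)$ for all small $r$.*

**Theorem 2.** *Let $n\ge3$.*

*(a) For every pair in $\mathcal K_n(R)$ and every $x\in\Omega$,*
$$\|D^2u(x)\|\le\exp\big(C(n,R)\sqrt{\ell(d(x))}\big).$$

*(b) There are $R_n,c>0$ such that $\Phi_n(R_n,r)\ge\exp(c\sqrt{\ell(r)})$ for all small $r$.*

*(c) If $\omega(r)\to0$ as $r\to0$, there are a single pair of convex domains and points $x_j$ with $d(x_j)\to0$ and*
$$\|D^2u(x_j)\|\ge\exp\big(\omega(d(x_j))\sqrt{\ell(d(x_j))}\big).$$

Thus, for fixed large $R$ and $r\to0$,
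$$\Phi_2(R,r)\asymp\log^3(1/r),\qquad \log\Phi_n(R,r)\asymp\sqrt{\log(1/r)}\quad(n\ge3).$$
In particular, polylogarithmic bounds hold in the plane and fail in every higher dimension.

**Theorem 3.** *The bounds 1(a), 1(b) and 2(a) hold for the optimal map between positive Hölder probability densities on $\overline\Omega$ and $\overline{\Omega^*}$. The constants then depend also on the Hölder exponent, the Hölder norms and the lower bounds of the densities.*

**Corollary 4.** *In the plane, $T$ is log-Lipschitz on $\overline\Omega$, and $\exp(c\|D^2u\|)\in L^1(\Omega)$ for some $c=c(\Omega,\Omega^*)>0$. Also $\|D^2u\|_{L^p(\Omega)}\le C(R)p^3$ for $p\ge1$. For $n\ge3$, $T$ has modulus of continuity $r\exp(C\sqrt{\ell(r)})$.*

*Proof.* Fix a ball $B(x_*,c)\subset\Omega$ and put $x_s=(1-s)x+sx_*$. Then $d(x_s)\ge cs$. For $r=|x-x'|\le1$, integrate the Hessian bound along the polygonal path $x,x_r,x'_r,x'$. The integral bounds follow from $|\{d<cs\}|\le1-(1-s)^n\le ns$. ∎

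### Method and credit

Theorem 2 uses the deficit in the monotonicity formula of Collins and Tong [CT], which is related to one of Yuan [Y]. We rederive the formula in the form we need. We show that the shape of the sections changes at a speed controlled by the square root of the deficit. For the examples, we bound the deficit from below by a balancing identity, in the spirit of the moment-map obstruction of [CFT].

In the plane we use the classical holomorphic structure on the graph of $\nabla u$, which goes back to Lewy and Jörgens. It was applied to transport problems in [JMPS, RS]. The new step is to study the complex slope of the chords issuing from a boundary point. Convexity gives a Riccati inequality for its mean imaginary part.

A logarithmic singularity already occurs in the example of [JMPS]. The triangle-to-square example is included only for completeness.

## 2. Sections and the monotonicity formula

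Unless stated otherwise, $c,C>0$ depend only on $n$ and $R$, and $a\approx b$ means $cb\le a\le Cb$. Note that $R\ge1$. Put
$$D(x,p)=u(x)-u(p)-Tp\cdot(x-p),$$
$$\rho(x,p)=(x-p)\cdot(Tx-Tp)=D(x,p)+D(p,x).$$

We use three known facts.

**(F1)** [C2, C3] The function $u$ is $C^1$ and strictly convex on $\overline\Omega$. It is smooth in $\Omega$, where $\det D^2u=1$. The map $T:\overline\Omega\to\overline{\Omega^*}$ is a homeomorphism. Its inverse is $\nabla v$, where $v$ is the Legendre transform of $u$.

**(F2)** There is $K=K(n,R)\ge1$ such that $D(p,x)\le K D(x,p)$ for all $x,p\in\overline\Omega$. Equivalently, $T$ maps the section of $u$ at $p$ of height $h$ into the section of $v$ at $Tp$ of height $Kh$. This belongs to Caffarelli's theory of sections [C4]; see [JS, §3] and [CT, Proposition 2.3(4)].

**(F3)** (Pogorelov's estimate; see [F].) Let $S\subset B_k$ be an open convex set containing a ball of radius $1/k$. If $w$ is convex, $\det D^2w=1$ in $S$, $w=1$ on $\partial S$ and $\min w=w(0)=0$, then $\|D^2w(0)\|\le C(n,k)$.

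### Centring

To *centre at* $p\in\overline\Omega$, translate both domains so that $p=Tp=0$, and take $u(0)=v(0)=0$. We work on the graph $\Sigma=\{(x,y):x\in\overline\Omega,\ y=Tx\}$ with the measure $d\mu=dx=dy$. On $\Sigma$,
$$\rho:=x\cdot y=u(x)+v(y)\le R^2,\qquad K^{-1}u\le v\le Ku .$$
Let $\gamma=1/(K+1)$. Integrating $s\frac{d}{ds}u(sx)=\rho(sx,0)$ gives
$$s^{1/\gamma}u(x)\le u(sx)\le s^{1/(1-\gamma)}u(x)\qquad(0\le s\le1).\tag{2.1}$$
The same holds for $v$. Let $S_h=\{x\in\overline\Omega:u\le h\}$ and $S_h^*=\{y\in\overline{\Omega^*}:v\le h\}$.

**Lemma 2.1.** *If $x\in S_h$ and $y'\in S_h^*$, then $|x\cdot y'|\le Ch$. Moreover, $\rho(x,x')\le C(\rho(x,p)+\rho(x',p))$ for all $x,x'\in\overline\Omega$.*

*Proof.* Let $x'=T^{-1}y'$ and $z=(x+x')/2$. Then
$$D(x,z)+D(x',z)=u(x)+u(x')-2u(z)\le(1+K)h.$$
By (2.1) centred at $x'$, and then (F2),
$$D(x,x')\le CD(z,x')\le CD(x',z)\le Ch.$$
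Since $0\le D(x,x')=u(x)+v(y')-x\cdot y'$, the first claim follows. For the second, take $h=\rho(x,p)+\rho(x',p)$ and use (F2) again. ∎

### The monotonicity formula

Write $H=D^2u(x)$. For an open convex set $U\subset\Omega$, exhaustion from inside gives
$$\int_U\operatorname{tr}H\,dx\le\sup_U|\nabla u|\;\mathcal H^{n-1}(\partial U).\tag{2.2}$$
Thus $T\in W^{1,1}(\Omega)\cap C(\overline\Omega)$, and likewise for $T^{-1}$. Let $\phi\in C^1(\mathbb R^{2n})$ and let $L$ be a symmetric matrix. The divergence theorem in $\Omega$ and $\Omega^*$, with outer normals $\nu$ and $\nu^*$, gives
$$\begin{aligned}
\int\big[\phi\operatorname{tr}L+Lx\cdot(\phi_x+H\phi_y)\big]\,dx&=\int_{\partial\Omega}\phi\,Lx\cdot\nu,\\
\int\big[\phi\operatorname{tr}L+Ly\cdot(\phi_y+H^{-1}\phi_x)\big]\,dy&=\int_{\partial\Omega^*}\phi\,Ly\cdot\nu^*.
\end{aligned}\tag{2.3}$$
All functions here are evaluated on $\Sigma$.

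Put $W=x-H^{-1}y$ and $Q=W\cdot HW\ge0$. Adding the two identities with $L=I$ gives
$$\int(2n\phi+Z\phi)\,d\mu=\int\phi\,d\mu_\partial,\qquad Z\phi:=(2x-W)\cdot\phi_x+(2y+HW)\cdot\phi_y.\tag{2.4}$$
The boundary measure $d\mu_\partial=x\cdot\nu\,dS_x+y\cdot\nu^*dS_y$ is nonnegative by convexity. Note that $Z\rho=4\rho+Q$.

Let $\eta(s)=(1-s)_+^2$, so that $\eta\le-\eta'$ on $[0,\infty)$. Below, $\eta$ and $\eta'$ are evaluated at $\rho/h$. Define $\Theta(h)=h^{-n/2}\int\eta\,d\mu$. Taking $\phi=\eta$ in (2.4) gives the Collins–Tong formula
$$-4h\Theta'(h)=\mathcal E(h):=h^{-n/2}\Big(\int|\eta'|\frac Qh\,d\mu+\int\eta\,d\mu_\partial\Big)\ge0.\tag{2.5}$$

### Normalization

Let $0<h\le h_0:=2R^2$ and $\det A=1$. Set
$$\tilde x=h^{-1/2}A^Tx,\qquad \tilde y=h^{-1/2}A^{-1}y,\qquad \tilde u=u/h,\qquad\tilde v=v/h.$$
Then $\tilde\rho=\rho/h$, $\tilde Q=Q/h$, $d\tilde\mu=h^{-n/2}d\mu$ and $H=A\tilde HA^T$. We say that $A$ *normalizes at height $h$* if $|\tilde x|\le C$ on $S_h$ and $|\tilde y|\le C$ on $S_h^*$. The quantity to be estimated is
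$$\Lambda_p(h)=h^{-1}\max\{|y|^2:(x,y)\in\Sigma,\ \rho\le h\}.$$

**Lemma 2.2.** *For $0<h\le h_0$, a normalizing matrix exists and $|S_h|\approx|S_h^*|\approx h^{n/2}$. Also*
$$\int_0^{h_0}\mathcal E(h)\,\frac{dh}h\le C.\tag{2.6}$$
*Every normalizing matrix $A$ has the following properties.*

*(i) On $\Sigma$, both $|\tilde x|$ and $|\tilde y|$ lie between $c\min(\tilde\rho^{\gamma},\tilde\rho^{1-\gamma})$ and $C\max(\tilde\rho^{\gamma},\tilde\rho^{1-\gamma})$.*

*(ii) $\int_{\{\tilde\rho\le1\}}(\operatorname{tr}\tilde H+\operatorname{tr}\tilde H^{-1})\,d\tilde\mu\le C$.*

*(iii) The $\tilde x$- and $\tilde y$-projections of $\{\tilde\rho\le\frac12\}$ each contain a ball of radius $c$.*

*(iv) $\Lambda_p(h)\approx\|A\|^2$.*

*Proof.* By (2.5), $\Theta(h)\ge\Theta(h_0)\ge c$. Hence $|S_h|,|S_h^*|\ge ch^{n/2}$.

By John's lemma, choose $A$ so that the image of $\operatorname{conv}(S_h\cup-S_h)$ lies between $B_r$ and $B_{\sqrt n r}$ for some $r$. By Lemma 2.1, the image of $S_h^*$ lies in $B_{C/r}$. The two volume bounds force $r\approx1$, so $A$ normalizes. This gives the upper volume bounds and $\Theta\le C$. Integrating (2.5) gives (2.6).

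For any normalizing $A$, the images of $S_h$ and $S_h^*$ are convex subsets of $B_C$ of volume at least $c$. So they contain balls of radius $c$. Since $\rho\le h/2$ on $S_h/(2K+2)$ and on $S_h^*/(2K+2)$, we get (iii), and then (iv).

For (i), let $k=\tilde u(\tilde x)\approx\tilde\rho$. If $k\ge1$, then $k^{\gamma-1}x\in S_h$ by (2.1), so $|\tilde x|\le Ck^{1-\gamma}$. If $k\le1$, then $S^*_{kh}\supset k^{1-\gamma}S_h^*$. By Lemma 2.1, $|\tilde x\cdot\tilde y'|\le Ck$ for all $\tilde y'$ in a ball of radius $ck^{1-\gamma}$, so $|\tilde x|\le Ck^\gamma$. The same argument applies to $\tilde y$. The lower bounds follow from $|\tilde x||\tilde y|\ge\tilde\rho$.

Finally, (ii) follows from (i) and (2.2), applied to $\tilde u$ and $\tilde v$ on their sections of height $1$. ∎

Taking $h=h_0$ and $A=I$ in (i) gives
$$c\rho^{1-\gamma}\le|x|,|y|\le C\rho^\gamma.\tag{2.7}$$

**Lemma 2.3.** *(a) If $p,q\in\overline\Omega$, $h\le h_0$ and $\rho(p,q)\le Ch$, then $\Lambda_p(h)\le C\Lambda_q(h)$.*

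*(b) For each $p\in\Omega$ there are $q\in\partial\Omega$ and $h\in[c\,d(p)^{1/\gamma},h_0]$ with $\|D^2u(p)\|\le C\Lambda_q(h)$.*

*(c) For each $p\in\overline\Omega$ and $h\le h_0$ there is $x\in\Omega$ with $d(x)\ge ch$ and $\|D^2u(x)\|\ge c\Lambda_p(h)$.*

*Proof.* (a) If $\rho(x,p)\le h$, then $\rho(x,q)\le Ch$ by Lemma 2.1. By (i) and (iv) at $q$, both $|Tx-Tq|^2$ and $|Tp-Tq|^2$ are at most $Ch\Lambda_q(h)$.

(b) Let $h=\min_{\partial\Omega}D(\cdot,p)$, attained at $q$. By (2.7), $h\ge c\,d(p)^{1/\gamma}$. Centre at $p$ and normalize at height $h$. Then (F3) gives $\|\tilde H(0)\|\le C$, so $\|D^2u(p)\|\le C\Lambda_p(h)$. Now apply (a).

(c) Take the $\tilde x$-ball from (iii). By (ii), the concentric ball of half the radius contains a point where $\operatorname{tr}\tilde H^{-1}\le C$. At that point $\|H\|\ge c\|A\|^2$ and $d(x)\ge ch^{1/2}/\|A\|$. Finally, $h\|A\|^2\le Ch\Lambda_p(h)\le C$. ∎

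## 3. The upper bound in all dimensions

**Proposition 3.1.** *For $n\ge2$, $p\in\overline\Omega$ and $h\le h_0$, we have $\Lambda_p(h)\le\exp(C\sqrt{\ell(h)})$.*

With Lemma 2.3(b), this proves Theorem 2(a).

*Proof.* Write $\Lambda=\Lambda_p(h)$ and define
$$M(h)=h^{-n/2-1}\int\eta\,|y|^2\,d\mu=\int\eta(\tilde\rho)\,|A\tilde y|^2\,d\tilde\mu .$$
By Lemma 2.2, $M(h)\approx\Lambda$. Apply (2.4) to $\phi=\eta|y|^2$. Since $Z|y|^2=4|y|^2+2y\cdot HW$, we get
$$-4hM'(h)=h^{-n/2-1}\Big(\int|\eta'|\frac Qh|y|^2d\mu+\int\eta|y|^2d\mu_\partial-2\int\eta\,y\cdot HW\,d\mu\Big).$$
The first two terms contribute between $0$ and $\Lambda\mathcal E$. For the third, use $|y\cdot HW|\le|y|\,Q^{1/2}(\operatorname{tr}H)^{1/2}$ and
$$\int\eta\,Q\,d\mu\le h^{n/2+1}\mathcal E,\qquad\int\eta\operatorname{tr}H\,d\mu\le Ch^{n/2}\Lambda .$$
The last bound follows from (ii) and (iv). By Cauchy–Schwarz, the third term contributes at most $C\Lambda\sqrt{\mathcal E}$ in absolute value. Hence
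$$|h(\log M)'(h)|\le C\big(\mathcal E(h)+\sqrt{\mathcal E(h)}\big).$$
Integrate from $h$ to $h_0$, using (2.6) and Cauchy–Schwarz. This gives $\log M(h)\le C+C\sqrt{\log(h_0/h)}$. ∎

## 4. Examples for $n\ge3$

We prove Theorem 2(b) and (c). It suffices to take $n=3$, since one can multiply both domains by $(0,1)^{n-3}$.

Let $\kappa:\mathbb R\to[\frac12,1]$ be $C^2$ and nondecreasing, with $\kappa''\le\kappa$. Put
$$g(x_1,x_2)=\sqrt{x_1x_2}\;\kappa\Big(\tfrac12\log\frac{x_1}{x_2}\Big),\qquad \mathcal C_\kappa=\{x_1,x_2>0,\ |x_3|<g(x_1,x_2)\}.$$
The function $g$ is $1$-homogeneous, and $g_{11}(z,1)=\frac14z^{-3/2}(\kappa''-\kappa)\le0$. So $g$ is concave and $\mathcal C_\kappa$ is a convex cone. Let
$$\Omega=\mathcal C_\kappa\cap\{x_1+x_2<a\},\qquad\Omega^*=\mathcal C_1\cap\{y_1+y_2<a^*\},$$
where $\mathcal C_1$ corresponds to $\kappa\equiv1$ and $a,a^*$ make the volumes equal to $1$. The diameters are bounded independently of $\kappa$, so all constants in this section are absolute.

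For all $x\in\overline\Omega$ and $y\in\overline{\Omega^*}$ we have $|x_3y_3|\le\sqrt{x_1y_1x_2y_2}$. Hence
$$x\cdot y\ge\tfrac12(x_1y_1+x_2y_2)\ge0.\tag{4.1}$$
So $\rho(T^{-1}0,0)=-T^{-1}0\cdot T0\le0$, which forces $T0=0$. Centre at $0$.

**Step 1: the normalizing matrices can be taken diagonal.** For $i=1,2$ let $X_i=\max_{S_h}x_i$ and $Y_i=\max_{S_h^*}y_i$. From (4.1) and $x\cdot y\le u(x)+v(y)$ we get $X_iY_i\le4h$. Also
$$ch^{3/2}\le|S_h|\le2(X_1X_2)^{3/2},\qquad ch^{3/2}\le|S_h^*|\le2(Y_1Y_2)^{3/2}.$$
Therefore $X_1X_2\approx Y_1Y_2\approx h$. With $s=s(h)=\frac12\log(X_1/X_2)$, the matrix $A=\operatorname{diag}(e^{-s},e^s,1)$ normalizes. Thus
$$\Lambda_0(h)\approx e^{2|s(h)|}.\tag{4.2}$$
In the normalized variables the two cones become $\mathcal C_{\kappa(s+\cdot)}$ and $\mathcal C_1$.

**Step 2: a lower bound for the deficit.** By (2.7), there is an absolute $h_1>0$ such that $\{\rho\le h_1\}$ meets neither truncating plane. We claim that
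$$\kappa(s(h)+1)-\kappa(s(h)-1)\le C\sqrt{\mathcal E(h)}\qquad(h\le h_1).\tag{4.3}$$

Work in the normalized variables and drop the tildes. Apply (2.3) with $L=\operatorname{diag}(1,-1,0)$ and $\phi=\eta(\rho)$, and subtract the two identities. The field $Ly$ is tangent to $\partial\mathcal C_1$, so the second boundary term vanishes. Using $Hx=y+HW$ and $H^{-1}y=x-W$, we obtain
$$\int_{\partial\Omega}\eta\,Lx\cdot\nu=\int\eta'\,(Lx\cdot HW+Ly\cdot W)\,d\mu .$$
The integrand on the right is bounded by $C|\eta'|Q^{1/2}(\operatorname{tr}H+\operatorname{tr}H^{-1})^{1/2}$. By (ii), the right side is at most $C\sqrt{\mathcal E(h)}$ in absolute value.

On each of the two graphs bounding the source cone,
$$-Lx\cdot\nu\,dS=\sqrt{x_1x_2}\;\kappa'\Big(s+\tfrac12\log\frac{x_1}{x_2}\Big)\,dx_1dx_2\ge0.$$
By (i), $\rho\le\frac12$ on $\overline\Omega\cap B_c$. In particular $B_c$ misses the truncating face, so $\Omega$ coincides with the cone in $B_c$, and $\eta\ge\frac14$ there. Restrict the boundary integral to $(x_1,x_2)=(re^{\tau},re^{-\tau})$ with $|\tau|\le1$ and $r\le c/10$. Its absolute value is then at least $c\int_{-1}^1\kappa'(s+\tau)\,d\tau$. This proves (4.3).

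**Step 3: the choice of $\kappa$.** Suppose that $\kappa'\ge\lambda/N$ on $[-2N,2N]$, where $N\ge1\ge\lambda>0$. By (4.3), $\mathcal E(h)\ge c\lambda^2/N^2$ whenever $h\le h_1$ and $|s(h)|\le N$. By (2.6), there is therefore an $h\ge\exp(-CN^2/\lambda^2)$ with $|s(h)|>N$. Now (4.2) and Lemma 2.3(c) give a point $x$ with
$$\ell(d(x))\le CN^2/\lambda^2,\qquad\|D^2u(x)\|\ge ce^{2N}.\tag{4.4}$$

For Theorem 2(b), take $\kappa(s)=\frac34+\frac14\tanh(s/N)$, with $N$ a small multiple of $\sqrt{\ell(r)}$. Here $\lambda$ is an absolute constant.

For Theorem 2(c), take
$$\kappa(s)=\frac34+\frac14\sum_{j\ge1}2^{-j}\tanh(s/N_j)$$
with large $N_j$. Applying (4.4) with $\lambda=c2^{-j}$ gives points $x_j$ with
$$\log\|D^2u(x_j)\|\ge N_j\ge c\,2^{-j}\sqrt{\ell(d(x_j))}.$$
Theorem 2(a) gives $\ell(d(x_j))\ge cN_j^2$, with $c$ independent of $\kappa$. So the $N_j$ can be fixed in advance, large enough that $d(x_j)\to0$ and $\omega(d(x_j))\le c2^{-j}$. ∎

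## 5. The plane: a holomorphic function on a strip

Let $n=2$ and centre at $p\in\partial\Omega$. Put $y^\perp=(y_2,-y_1)$ and
$$F=x_1+iy_2,\qquad G=-x_2+iy_1,\qquad\zeta=F-iG=(x_1+y_1)+i(x_2+y_2).$$
Since $T$ is monotone, $\zeta$ is injective on $\Sigma$. Its Jacobian with respect to $x$ is $\det(I+H)>0$. So $\zeta$ maps $\Sigma$ homeomorphically onto the closure of a Jordan domain, preserving orientation. As $H$ is symmetric,
$$dF\wedge dG=(\det H-1)\,dx_1\wedge dx_2=0.\tag{5.1}$$
Hence $dF\wedge d\zeta=dG\wedge d\zeta=0$, so $F$ and $G$ are holomorphic functions of $\zeta$.

Let $p'\in\partial\Omega$ be a farthest point from $p$. Then $\rho(p')\ge c$ by (2.7). The theorems of Riemann and Carathéodory give a homeomorphism
$$z=t+i\theta:\ \Sigma\setminus\{p,p'\}\to\mathbb R\times[0,1],$$
holomorphic in $\zeta$ in the interior, with $t\to+\infty$ at $p$ and $t\to-\infty$ at $p'$. Let $\Gamma_t=\{t\}\times[0,1]$ and $h(t)=\rho(t,0)$.

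We have $x+iy^\perp=(F,-G)$. For a normalizing matrix, $\det A=1$ gives
$$\tilde x+i\tilde y^\perp=h^{-1/2}A^T(x+iy^\perp).\tag{5.2}$$
So $\tilde F$ and $\tilde G$ are holomorphic too. Their Jacobians with respect to $\tilde x$ are $\tilde H_{22}$ and $\tilde H_{11}$. With gradients taken in $(t,\theta)$, it follows that
$$\iint_{\{\tilde\rho\le1\}}\big(|\nabla\tilde x|^2+|\nabla\tilde y|^2\big)\,dt\,d\theta=2\int_{\{\tilde\rho\le1\}}\operatorname{tr}\tilde H\,d\tilde\mu\le C.\tag{5.3}$$

**Lemma 5.1.** *(a) If $t(z_1)\le t(z_0)+1$, then $\rho(z_1)\ge c\rho(z_0)$. In particular, $\rho\approx h(t)$ on $\Gamma_t$.*

*(b) After a translation of $t$, we have $h(0)\approx1$, and for $t\ge0$,*
$$|x|,|y|\le\tfrac14\ \text{ on }\Gamma_t,\qquad \ell(h(t))\approx1+t.$$

*Proof.* In any normalization, $\tilde\Omega$ contains a ball $B(x_*,c)$ with $|x_*|\le C$. If $\xi\in\partial\tilde\Omega$, $|\xi|\le C$ and $w\in\overline{\tilde\Omega}$, then
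$$\operatorname{dist}(\xi,[w,x_*])\ge c\min(1,|w-\xi|).\tag{5.4}$$
Indeed, the distance from $\xi$ to $(1-s)w+sx_*$ is at least $cs$ by convexity. It is also at least $(1-s)|w-\xi|-Cs$.

(a) Normalize at height $\rho(z_0)$. Let $\Pi_0$ be the broken line from $\tilde x(z_0)$ through $x_*$ to $\tilde x(p')$. By (i) and (5.4), it stays at distance at least $c$ from $0$. So $\rho\ge c_2\rho(z_0)$ on $\Pi_0$, for a constant $c_2>0$. We may assume that
$$\Delta:=\log\big(c_2\rho(z_0)/\rho(z_1)\big)>0.$$
On the segment $\Pi_1$ from $x(z_1)$ to $0$ we have $\rho\le\rho(z_1)$.

In the strip, $\Pi_0$ runs from $z_0$ to $t=-\infty$. The path $\Pi_1$ meets $\Gamma_{t(z_0)+1}$ and runs to $t=+\infty$. Hence every circle $|z-z_0|=r$ with $2\le r\le3$ meets both paths.

Let $f$ be $\log\rho$ truncated to the interval $[\log\rho(z_1),\log(c_2\rho(z_0))]$. By (5.3), the Dirichlet integral of $\log\rho$ over any set $\{h/e\le\rho\le h\}$ is at most $C$. So the Dirichlet integral of $f$ over the strip is at most $C(1+\Delta)$.

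Extend $f$ to the plane by repeated reflection. It oscillates by $\Delta$ on each of the circles above. Cauchy–Schwarz and integration in $r$ give $\Delta^2\le C(1+\Delta)$. Thus $\Delta\le C$.

(b) The function $h(t)$ tends to $\rho(p')\ge c$ at $-\infty$ and to $0$ at $+\infty$. Translate $t$ so that $h(0)=c_1$, a small constant. By (a), $\rho\le Cc_1$ on $\{t\ge0\}$. By (2.7), $|x|,|y|\le\frac14$ there. Iterating (a) gives $h(t)\ge e^{-C(1+t)}$.

For the reverse bound, let $E_k=\{t\ge0:e^{-k-1}<h(t)\le e^{-k}\}$. If $E_k\ne\emptyset$, normalize at a height $Ce^{-k}$ such that $c\le\tilde\rho\le1$ on $\Gamma_t$ for all $t\in E_k$. For such $t$, the boundary point $\xi=\tilde x(t,0)$ has $|\xi|\approx1$. If $c_1$ is small enough, then $\tilde\rho(p')$ is large, and (i) gives $|\tilde x(p')|\ge|\xi|+1$.

The broken line from $0$ through $x_*$ to $\tilde x(p')$ must cross $\tilde x(\Gamma_t)$. By (5.4), it stays at distance at least $c$ from $\xi$. So $\tilde x(\Gamma_t)$ has length at least $c$, and $\int_0^1|\nabla\tilde x|^2d\theta\ge c$. By (5.3), $|E_k|\le C$.

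By (a), $h(t')\ge ch(t)$ for $0\le t'\le t$. So $[0,t]$ is covered by at most $C\ell(h(t))$ of the sets $E_k$. Hence $t\le C\ell(h(t))$. ∎

### The chord slope

Since $\operatorname{Im}(G\bar F)=\rho>0$, the function $\sigma=G/F$ is continuous on the closed strip and holomorphic inside. We have
$$\operatorname{Im}\sigma=\frac{\rho}{x_1^2+y_2^2},\qquad P:=\operatorname{Re}\sigma=\frac{y_1y_2-x_1x_2}{x_1^2+y_2^2}.$$
Put $a=-x_2/x_1$ and $b=y_1/y_2$. Then $P$ is the weighted mean of $a$ and $b$ with weights $x_1^2$ and $y_2^2$. A term of weight zero is omitted: $P=b$ if $x_1=0$, and $P=a$ if $y_2=0$. If $x_1y_2\ne0$, then $x_1y_2(b-a)=\rho$, and so
$$(P-a)(b-P)=(\operatorname{Im}\sigma)^2.\tag{5.5}$$

An index $+$ denotes the value at $(t,0)$, and an index $-$ the value at $(t,1)$. Define
$$m(t)=\int_0^1\operatorname{Im}\sigma(t,\theta)\,d\theta>0.$$
Cauchy's theorem on rectangles gives
$$m'(t)=P_+(t)-P_-(t).\tag{5.6}$$

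Normalize at height $h(t)$. On $\Gamma_t$, the vectors $\tilde x$ and $\tilde y^\perp$ are bounded, and $|\det(\tilde x,\tilde y^\perp)|=\tilde\rho\approx1$. By (5.2), for every vector $e$,
$$(e\cdot x)^2+(e\cdot y^\perp)^2\approx h(t)\,|A^{-1}e|^2\quad\text{on }\Gamma_t.$$
In the plane $\|A^{-1}\|=\|A\|$. Therefore, on $\Gamma_t$,
$$\operatorname{Im}\sigma\approx m(t)\le C\Lambda_p(h(t)),\qquad\Lambda_p(h(t))\approx\frac{|x|^2+|y|^2}{\rho}.\tag{5.7}$$
Also $|\sigma|\le C$ on $\Gamma_0$, because $|F||G|\ge\rho\ge c$ there.

### Chord directions

Choose continuous arguments $\alpha$ of $x$ and $\beta$ of $y$ on $\Sigma\setminus\{p\}$ with $|\alpha-\beta|<\pi/2$. This is possible because $x\cdot y>0$. Then $a=-\tan\alpha$ and $b=\cot\beta$.

The counterclockwise boundary leaves $p$ along $\theta=1$ and returns along $\theta=0$. By convexity, $\alpha_+$ is nondecreasing in $t$, $\alpha_-$ is nonincreasing, and $\alpha_+-\alpha_-\le\pi$. The same holds for $\beta_\pm$, since $T$ preserves orientation.

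By Lemma 5.1(b), the part of $\Omega$ outside the sector $\alpha_-(0)\le\alpha\le\alpha_+(0)$ lies in $\overline B_{1/4}$. So the sector contains at least half the area of $\Omega$. The same holds for $\Omega^*$. With $\delta=1/(2R^2)$, this gives
$$\alpha_+-\alpha_-\ge2\delta,\qquad\beta_+-\beta_-\ge2\delta\qquad(t\ge0).\tag{5.8}$$

We shall use three symmetries.

* A common rotation of $x$ and $y$ changes $\sigma$ but not the strip.
* Exchanging $x$ and $y$ does not change $\zeta$, $\rho$ or the strip.
* The reflection $(x_2,y_2)\mapsto(-x_2,-y_2)$, with $\theta\mapsto1-\theta$, exchanges the two sides and replaces $\sigma$ by $-\bar\sigma$.

## 6. The planar upper bounds

Suppose that
$$|\alpha_\pm|\le\pi/2\quad\text{on }[0,\tau].\tag{6.1}$$
Then $|\beta_\pm|<\pi$ there. Put $C_0=\cot\delta$. By (5.8), $\alpha_+\ge-\pi/2+2\delta$ and $\beta_+\ge-\pi+2\delta$. So $a_+\le C_0$ whenever it is defined, and $b_+\le C_0$ if $\beta_+<0$. The other side is symmetric. Since $P$ is a mean of $a$ and $b$, on $[0,\tau]$ we have
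$$P_+\le\begin{cases}C_0,&\beta_+\le0,\\ \max(C_0,\cot\beta_+),&\beta_+>0,\end{cases}\qquad
-P_-\le\begin{cases}C_0,&\beta_-\ge0,\\ \max(C_0,\cot|\beta_-|),&\beta_-<0.\end{cases}\tag{6.2}$$

Given $\tau\ge0$, the *$\tau$-frame* is the rotation for which $\alpha_+(\tau)=\pi/2$. In this frame (6.1) holds. At $(\tau,0)$ we have $x_1=0$ and $\rho=|x|y_2$, so $\operatorname{Im}\sigma=|x|^2/\rho$. Exchanging $x$ and $y$ and using (5.7), we get
$$\Lambda_p(h(\tau))\approx m(\tau)+m^*(\tau).\tag{6.3}$$
Here $m$ is computed in the $\tau$-frame, and $m^*$ is the same quantity for the exchanged problem, in its own $\tau$-frame. Every bound on $m$ below applies equally to $m^*$.

### Proof of Theorem 1(a)

We show that (6.1) implies
$$m(\tau)\le C(1+\tau)^3.\tag{6.4}$$

By (5.8), either $\beta_-(0)\le-\delta$ or $\beta_+(0)\ge\delta$. By reflection we may assume the former. Then $\beta_-\le-\delta$ on $[0,\tau]$, and (5.6) and (6.2) give
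$$m'\le C_0+P_+ .$$
Let $N=C_1(1+\tau)^2$, with $C_1$ large. It suffices to prove that $P_+\le2N$ on $[0,\tau]$.

We have $P_+(0)<N$. Suppose that $P_+$ reaches $N$, for the first time at $t_0\le\tau$. By (6.2), at every time when $P_+>C_0$ we have $\beta_+\in(0,\pi)$ and $P_+\le b_+$. Moreover, $b_+=\cot\beta_+$ is nonincreasing on the interval where $\beta_+>0$. So if $b_+(t_0)\le2N$, then $P_+\le2N$ on $[t_0,\tau]$, as required.

Suppose instead that $b_+(t_0)>2N$. At every $t\le t_0$ with $P_+(t)>C_0$, we then have $b_+(t)-P_+(t)\ge N$. In particular $x_1y_2\ne0$ there. By (5.5), (5.7) and $a_+\le C_0$,
$$P_+\le C_0+\frac{Cm^2}{N}\quad\text{on }[0,t_0].\tag{6.5}$$
As long as $m^2\le N$, this gives $m'\le C$. So $m(t)\le C_2(1+t)$, with $C_2$ independent of $C_1$. If $C_1>C_2^2$, continuity shows that $m^2<N$ on all of $[0,t_0]$. Then (6.5) gives $N=P_+(t_0)\le C_0+C$, which is false for large $C_1$. This proves (6.4).

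Every $h\le h(0)$ equals $h(\tau)$ for some $\tau\ge0$. By (6.3), (6.4) and Lemma 5.1(b), $\Lambda_p(h)\le C\ell(h)^3$. For $h\ge h(0)$ this bound is trivial. Lemma 2.3(b) finishes the proof. ∎

### Proof of Theorem 1(b)

In this proof constants may depend on the domains. By Lemma 2.3(b), it suffices to show that $\Lambda_p(h)\le C\ell(h)$ uniformly in $p\in\partial\Omega$.

**Step 1: obliqueness.** At every boundary point,
$$|\alpha_\pm(\infty)-\beta_\pm(\infty)|<\pi/2.\tag{6.6}$$
This is [SY, Theorem 3.1], and (5.6) gives a short proof. If it fails, by symmetry we may assume $\alpha_+(\infty)=\pi/2$ and $\beta_+(\infty)=\pi$. Then (6.1) holds for all $\tau$, and $\beta_-\ge0$. So $-P_-\le C_0$. On the other hand $P_+\to-\infty$, since it is a mean of $-\tan\alpha_+$ and $\cot\beta_+$. Thus $m'\to-\infty$, contradicting $m>0$.

**Step 2: a bound at each fixed point.** We show that $\Lambda_p(h)\le C_p\ell(h)$. Measure angles in a fixed frame. In the $\tau$-frame, the angles $\beta_\pm(t)$ become
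$$\beta_\pm(t)-\alpha_+(\tau)+\pi/2 .$$
These have limits $\lambda_\pm$ as $t,\tau\to\infty$, and $\lambda_+>0$ by (6.6).

The expression with index $-$ is nonincreasing in both $t$ and $\tau$. If $\lambda_-\ge0$, it is always nonnegative. If $\lambda_-<0$, it is at most $\lambda_-/2$ for large $t$ and $\tau$.

In either case, (6.2) gives $t_p$ and $C_p$ such that, for every $\tau\ge t_p$, we have $m'\le C_p$ on $[t_p,\tau]$ in the $\tau$-frame. By (5.7), $m(t_p)\le C\Lambda_p(h(t_p))$ in every frame. So $m(\tau)\le C_p(1+\tau)$. The claim follows from (6.3) and Lemma 5.1(b).

**Step 3: uniformity.** Orient the chords of a boundary arc counterclockwise. On a short arc with one endpoint at a given point, all chords are close in direction to the one-sided tangent there. So (6.6) and compactness give a finite set $V\subset\partial\Omega$ and $\delta'>0$ with the following property. If $I$ is a component of $\partial\Omega\setminus V$, then any chord of $I$ and any chord of $T(I)$ make an angle of at most $\pi/2-\delta'$.

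Step 2 covers the finitely many points of $V$. Let $p$ lie in a component $I$. Let $t_0\ge0$ be minimal such that the boundary points $(t,0)$ and $(t,1)$ lie in $I$ for all $t>t_0$.

We first check that
$$\Lambda_p(h)\le C\ell(h)\qquad\text{for }h(t_0)\le h\le h_0.\tag{6.7}$$
This is trivial if $t_0=0$. Otherwise an endpoint of $\Gamma_{t_0}$ is a point $q\in V$, and $\rho(p,q)\le Ch(t_0)$. Then (6.7) follows from Lemma 2.3(a) and Step 2 at $q$.

If $h<h(t_0)$, then $h=h(\tau)$ for some $\tau>t_0$. The vector $-x_+(\tau)$ is a chord of $I$. For $t_0<t\le\tau$, the vectors $-y_+(t)$ and $y_-(t)$ are chords of $T(I)$. Hence $\beta_+(t)\ge\delta'$ and $\beta_-(t)\le-\delta'$ in the $\tau$-frame. By (6.2), $m'\le C$ on $(t_0,\tau]$, with $C$ independent of $p$. By (5.7) and (6.7),
$$m(\tau)\le C\Lambda_p(h(t_0))+C\tau\le C\ell(h).$$
Now (6.3) completes the proof. ∎

## 7. The planar examples

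We prove Theorem 1(c).

### A triangle and a square

The map $T$ is a bijection between the boundaries. So some vertex of the square is the image of a point $p$ in an open side of the triangle. Centre at $p$ and rotate so that this side lies on $\{x_1=0\}$ and $\Omega\subset\{x_1>0\}$.

For large $t$ we have $\alpha_\pm=\pm\pi/2$. The angles $\beta_+\in(0,\pi)$ and $\beta_-\in(-\pi,0)$ are then constant and differ by $\pi/2$. So $m'=\cot\beta_+-\cot\beta_-$ is a positive constant. By (5.7) and Lemma 5.1(b), $\Lambda_p(h)\ge c\,\ell(h)$ for small $h$. Lemma 2.3(c) gives the claim.

### The cubic rate

For large $N$, take the two triangles of area $1$
$$\overline\Omega=\sqrt2\operatorname{conv}\{(0,0),(0,-1),(1,-1)\},\qquad
\overline{\Omega^*}=\sqrt2\operatorname{conv}\{(0,0),(0,-1),(1,1/N)\}.$$
Their diameters are at most $3$, so the constants below are independent of $N$.

Let $p=T^{-1}0$. Since $x\cdot y\ge-2/N$ on $\overline\Omega\times\overline{\Omega^*}$,
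$$\rho(p,0)=-p\cdot T0\le2/N.$$
By (2.7), $|p|\le CN^{-\gamma}$. Also $(1,-1)\cdot y\ge0$ on $\overline{\Omega^*}$, so $p$ cannot be a positive multiple of $(1,-1)$. Therefore $p=(0,-\epsilon)$ with $0\le\epsilon\le CN^{-\gamma}$.

Centre at $p$, without rotating. The upper vertex of $\Omega$ is now $(0,\epsilon)$. By Lemma 5.1(b), for $t\ge0$ the points $x_-(t)$ and $y_-(t)$ lie on the negative vertical axis, and $y_+(t)$ lies on the ray through $(1,1/N)$. Thus
$$P_-=0,\qquad b_+=N,\qquad m'=P_+ .$$

Since $|x_+(0)|\ge c$, the point $x_+(t)$ starts on the slanted side. There $x_+=(s,\epsilon-s)$ with $s=s(t)$ decreasing and $s(0)>2\epsilon$. Let $t_1$ be the time when $s=2\epsilon$, with $t_1=\infty$ if $\epsilon=0$.

On $[0,t_1)$ we have $a_+=1-\epsilon/s\in[\frac12,1]$ and $a_+<P_+<N$. By (5.5) and (5.7),
$$m'=a_++\frac{(\operatorname{Im}\sigma_+)^2}{N-P_+}\ge c\Big(1+\frac{m^2}{N}\Big).$$
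So $\frac{d}{dt}\arctan(m/\sqrt N)\ge c/\sqrt N$, which forces $t_1\le C\sqrt N$. In particular $\epsilon>0$.

Let $t_2$ be the time when $x_+$ reaches the vertex. Then $|x_+(t_2)|=\epsilon$ and $|x_+(t_1)|=\sqrt5\,\epsilon$. By (2.7) and Lemma 5.1(b), $1+t\approx\ell(|x_+(t)|)$. Hence $t_2\le C\sqrt N$.

For $t\ge t_2$, the point $x_+$ lies on the vertical axis, so $m'=b_+=N$. At $\tau=t_2+\sqrt N$ we therefore have
$$m(\tau)\ge N^{3/2},\qquad h(\tau)\ge e^{-C\sqrt N}.$$
By (5.7) and Lemma 2.3(c), there is $x$ with $d(x)\ge e^{-C\sqrt N}$ and $\|D^2u(x)\|\ge cN^{3/2}$. Taking $\sqrt N$ to be a small multiple of $\ell(r)$ gives $\Phi_2(3,r)\ge c\,\ell(r)^3$. ∎

## 8. Hölder densities

We prove Theorem 3. Let $f$ and $g$ be the densities, so that $\det H=J:=f(x)/g(y)\approx1$.

Facts (F1) and (F2) hold by the same references, with this equation and with $u\in C^2(\Omega)$ in place of smoothness [C1]. We used only two derivatives of $u$. The maps $T$ and $T^{-1}$ are Hölder continuous [C3]. The bound (2.7) also holds, since its proof at $h=h_0$ does not use the monotonicity formula.

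After centring at $p$, dilate $y$ so that $J(p)=1$. This preserves angles, and changes volumes, diameters, $\rho$, $H$ and $\Lambda_p$ by bounded factors. For some $\varepsilon>0$ we then have
$$|J-1|\le C\rho^{\varepsilon}.$$
Put $d\mu=dx$, so that $dy=J\,d\mu$. The upper bounds used the exact equation $J=1$ in three places.

**1. The identity (2.4).** Its left side acquires the error
$$\int(J-1)(n\phi+Y\phi)\,d\mu,\qquad Y\phi:=y\cdot(\phi_y+H^{-1}\phi_x).$$
For $\phi=\eta$ we have $Y\eta=\eta'\,(\rho+y\cdot H^{-1}y)/h\le0$. So the second identity in (2.3) gives $\int|Y\eta|\,dy\le n\int\eta\,dy$. Hence (2.5) becomes
$$-4h\Theta'=\mathcal E+O(h^\varepsilon\Theta).$$
This still gives $\Theta\ge c$, and then all of Lemma 2.2. Similarly, $|Y(\eta|y|^2)|\le|y|^2(|Y\eta|+2\eta)$ gives
$$|h(\log M)'|\le C(\mathcal E+\sqrt{\mathcal E}+h^\varepsilon).$$
So Proposition 3.1 holds.

**2. Pogorelov's estimate in Lemma 2.3(b).** By (iii), $h^{1/2}\|A^{-1}\|\le C$. So $J$ has bounded Hölder norm as a function of $\tilde x$. Caffarelli's interior $C^{2,\alpha}$ estimate [C1] gives (F3) for such right sides, bounded between positive constants. This proves the bound 2(a).

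**3. Holomorphy when $n=2$.** Define $\zeta$ and the strip as before. Now (5.1) reads $dF\wedge dG=(J-1)\,dx_1\wedge dx_2$. Since $\det(I+H)\ge1$,
$$|F_{\bar\zeta}|+|G_{\bar\zeta}|\le|J-1|\le C\rho^\varepsilon.$$
Write $\Lambda=\Lambda_p(h)$. On $\{\rho\le h\}$ we have $|F|+|G|\le C\sqrt{h\Lambda}$, so the $\zeta$-image of this set has area at most $Ch\Lambda$. By conformal invariance,
$$\iint_{\{\rho\le h\}}\big(|F_{\bar z}|^2+|G_{\bar z}|^2\big)\,dt\,d\theta\le Ch^{1+2\varepsilon}\Lambda.\tag{8.1}$$

For a complex function $w$ we have $|\nabla w|^2=2\operatorname{Jac}w+4|w_{\bar z}|^2$. So by (5.2), the identity in (5.3) acquires an error of at most $Ch^{2\varepsilon}\Lambda^2$. This is bounded, by Proposition 3.1. Thus Lemma 5.1, (5.7) and (5.8) hold, with adjusted constants.

On $\{k\le t\le k+1\}$ we have $\rho\approx h:=h(k)$ and $|F|^2\ge ch/\Lambda$. By (8.1), Proposition 3.1 and Lemma 5.1(b),
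$$\iint_{\{k\le t\le k+1\}}|\sigma_{\bar z}|^2\,dt\,d\theta\le Ch^{2\varepsilon}\Lambda^4\le Ce^{-ck}.$$
So $\iint_{\{t\ge0\}}|\sigma_{\bar z}|\le C$. By Green's formula, (5.6) is replaced by
$$\Big|m(t_2)-m(t_1)-\int_{t_1}^{t_2}(P_+-P_-)\,dt\Big|\le C\qquad(0\le t_1\le t_2).$$
Every use of (5.6) in Section 6 integrates it over an interval, and the additive constant is absorbed in each case. The other relations used there are algebraic or follow from convexity. This proves the bounds 1(a) and 1(b). ∎
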